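\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Shock fluctuations and invariant measures of ASEP with a slow bond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The asymmetric simple exclusion process (ASEP) with one slow bond is a basic model of a bottleneck, and it has no known exact solution. On a ring of size $L$, the jam behind the bond ends in a stationary shock. Janowsky and Lebowitz predicted that this shock fluctuates on the scale $L^{1/3}$ at half filling and on the scale $L^{1/2}$ otherwise. We prove this for every asymmetry, whenever the slow bond lowers the maximal current, and we find the limiting processes. Under the same condition we determine all invariant measures on the line. In the totally asymmetric case the condition holds for every slow bond, and the classification answers a question of Liggett.
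\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Model and previous results}
In ASEP each site holds at most one particle. A particle attempts to jump to the right at rate $p$ and to the left at rate $q$, where $q\ge0$ and $p-q=1$. Jumps onto occupied sites are suppressed. The case $q=0$ is TASEP. The Bernoulli measure $\nu_\rho$ is invariant and carries the current $\rho(1-\rho)$, and its characteristics have speed $1-2\rho$. An upward jump of the density is a shock. We locate it by a second class particle $Q$, the discrepancy between two coupled systems that differ at one site.

For Bernoulli initial data the shock is Gaussian on the scale $t^{1/2}$ \cite{FF}. For TASEP with deterministic data it fluctuates on the scale $t^{1/3}$ \cite{FGN,FN}. Zhang \cite{Z} found the $t^{1/3}$ fluctuations for TASEP with Bernoulli data too, by subtracting the contribution of the initial condition.

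Now multiply both rates across the bond between $0$ and $1$ by $r\in(0,1)$. This model was introduced by Janowsky and Lebowitz \cite{JL}. Let $J$ be the long time mean current through the slow bond on $\Z$, from the step initial condition $\mathbf 1_{x\le0}$. One has $r/4\le J\le1/4$ (see Section 2). Throughout the paper we assume
\begin{equation}\label{ass}
J<1/4,\qquad\text{and we put}\qquad v=\sqrt{1-4J},\quad \rho_\pm=(1\pm v)/2 .
\end{equation}
This is the condition for the bond to create a jam. For TASEP it holds for every $r<1$, by the theorem of Basu, Sidoravicius and Sly \cite{BSiS}. For $q>0$ it holds at least when $r<1/(4p)$, since $J\le rp$. It is expected for every $r<1$, but we do not prove this.

We consider two problems. The first is on a ring of $L$ sites with mean density in $(\rho_-,\rho_+)$. The density is then $\rho_-$ after the slow bond and $\rho_+$ before it (see \cite{Se} for the hydrodynamics of TASEP with a slow bond), and the two phases meet in a shock. From simulations and a heuristic argument, Janowsky and Lebowitz predicted that the shock fluctuates on the scale $L^{1/2}$, except at half filling, where the scale is $L^{1/3}$. We know of no published proof.

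The second problem is to find the invariant measures on $\Z$ \cite[p.~307]{L99}. For TASEP, Basu, Sarkar and Sly \cite{BSaS} constructed one for each density outside $[\rho_-,\rho_+]$, and one with density $\rho_+$ on the left and $\rho_-$ on the right. They record two further questions of Liggett: whether there are other nontrivial extremal invariant measures, and what happens for ASEP.

\subsection{New results and methods}
We solve both problems for every $q$, under \eqref{ass}.

Each jump across the slow bond sends a particle to the right and a hole to the left. So one and the same Gaussian noise travels along the characteristics in both directions. At half filling its two copies reach the shock together and cancel, as argued in \cite{JL}. The ring therefore performs the subtraction of \cite{Z} by itself. We show that what remains is the difference of two KPZ fixed points with a \emph{common} Brownian initial condition. On the line, the independence of the $t^{1/3}$ fluctuations on the two sides is what prevents the slow bond from holding a shock in place.

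The proofs in \cite{BSiS,BSaS} use geodesics of last passage percolation and their pinning to the defect. No such representation is known for $q>0$. We use paths that are geodesic up to a power of a logarithm, in the role that backward geodesics have in \cite{FN}. These paths cannot see a single particle close to the slow bond, and a separate argument on two scales shows that the second class particle is not trapped there. The only integrable input concerns homogeneous ASEP with step initial conditions.

\subsection{Main results}
For comparison, we first recall the result for the homogeneous line.

\begin{theorem}[\cite{Z}]\label{thm:old}
Start TASEP from Bernoulli densities $\lambda_-<\lambda_+$ on the two sides of the origin, with $Q_0=0$. Let $N_t$ be the centered initial number of particles within distance $(\lambda_+-\lambda_-)t$ of the origin. Then
\[t^{-1/3}\Big(Q_t-(1-\lambda_--\lambda_+)t+\frac{N_t}{\lambda_+-\lambda_-}\Big)\]
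converges in law to a weighted difference of two independent Baik--Rains variables.
\end{theorem}

Take the ring $\{1,\dots,L\}$, with the slow bond between $L$ and $1$. Put $N$ particles and one second class particle $Q_t$ on it, and let the process be stationary. Assume $N/L\to\rho\in(\rho_-,\rho_+)$, and define
\[m=L-2N,\quad x_L=\frac L2+\frac m{2v},\quad T=\frac L{2v},\quad
\alpha_L=\frac{J^{2/3}T^{1/3}}v,\quad \beta_L=\frac{2J^{1/3}T^{2/3}}v .\]
Proposition \ref{prop:clt} shows that the integrated current through the slow bond on $\Z$, from the step, is asymptotically normal with variance $\sigma^2t$, where $\sigma>0$. Like $J$, the constant $\sigma$ depends only on $p$ and $r$ and is not explicit. Let $B$ be a standard two-sided Brownian motion and let $\cS_-,\cS_+$ be Airy sheets \cite{DOV}, all three independent. Put
\[\fh_\pm(u)=\max_{y\in\R}\big\{\sqrt2\,\varsigma B(y)+\cS_\pm(y,u)\big\},\qquad \varsigma^2=\frac{\sigma^2}{vJ}.\]
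These are KPZ fixed points at time one \cite{MQR}. The law of $\fh_\pm(0)$ was studied in \cite{CFS}. For $\varsigma=1$ it is the Baik--Rains law.

\begin{theorem}\label{thm:ring}
The following limits hold for finite dimensional distributions in $u\in\R$, together with all joint moments.

(a) If $m/(2v^2\beta_L)\to b\in\R$, in particular at half filling, then
\[\frac{Q_{\beta_Lu}-x_L}{\alpha_L}\to\fh_-(u-b)-\fh_+(u+b).\]

(b) If $|m|/L^{2/3}\to\infty$, in particular if $\rho\ne1/2$, then
\[\frac{v^2}{\sigma\sqrt{|m|}}\big(Q_{|m|u/v^2}-x_L\big)\to B(u+1)-B(u).\]
\end{theorem}

\begin{corollary}\label{cor:var}
$\Var Q_0$ is of exact order $|L-2N|+L^{2/3}$. At half filling $L^{-2/3}\Var Q_0$ has a positive limit, and the limit law is not Gaussian.
\end{corollary}

Away from half filling we have the analogue of Theorem \ref{thm:old}. Let $\mathcal J_t$, $t\in\R$, be the integrated current through the slow bond of the ring, with $\mathcal J_0=0$. Put
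\[W(t)=2(\mathcal J_t-Jt),\qquad T_-=x_L/v,\qquad T_+=(L-x_L)/v.\]

\begin{theorem}\label{thm:hidden}
Let $\rho\neq1/2$ and $\lambda=\lim x_L/L$. If $X,X'$ are independent copies of $\fh_-(0)$, then
\[\frac1{\alpha_L}\Big(Q_0-x_L-\frac{W(-T_+)-W(-T_-)}{2v}\Big)\to(2\lambda)^{1/3}X-(2-2\lambda)^{1/3}X'\]
in law and with all moments.
\end{theorem}

Our last result is on the line. Densities at $\pm\infty$ are meant as almost sure limits of spatial averages.

\begin{theorem}\label{thm:inv}
The extremal invariant measures of ASEP on $\Z$ with a slow bond are exactly the following.
\begin{enumerate}
\item The empty configuration, the full configuration, and the blocking measures of homogeneous ASEP.
\item For each $\rho\in(0,\rho_-)\cup(\rho_+,1)$, one measure $\mu_\rho$ with density $\rho$ at both ends.
\item One measure $\mu_*$ with density $\rho_+$ at $-\infty$ and $\rho_-$ at $+\infty$.
\end{enumerate}
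From the step initial condition the process converges in law to $\mu_*$.
\end{theorem}

\subsection{Outline}
Section 2 constructs backward paths. Section 3 shows that the slow bond attracts them and expels the second class particle. Section 4 treats the current. Section 5 expresses $Q_t$ through two variational problems, one for each side of the shock. Section 6 takes their limits and proves the results on the ring. Section 7 proves Theorem \ref{thm:inv} and does not use Sections 5 and 6. Two technical lemmas are proved in the Appendix.

\section{ASEP height function and backward paths}
A height function of a configuration $\eta$ is a map $f:\Z\to\Z$ with $f(x)-f(x-1)=1-2\eta(x)$. Bond $x$ joins the sites $x$ and $x+1$. It has an up-clock of rate $pr_x$ and a down-clock of rate $qr_x$. When they ring, $f(x)$ is replaced by
\[\min(f(x-1),f(x+1))+1,\qquad\text{respectively}\qquad\max(f(x-1),f(x+1))-1.\]
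Here $r_x=r$ on a set $\mathcal B$ of slow bonds, and $r_x=1$ elsewhere. We use three systems: the \emph{homogeneous} one ($\mathcal B=\emptyset$), the \emph{line} ($\mathcal B=\{0\}$), and the \emph{ring} ($\mathcal B=L\Z$, where bonds $x$ and $x+L$ share their clocks). Each is invariant under the reflection $x\mapsto-x$ of height functions. On the ring we lift $Q$ to a single particle on $\Z$.

Let $S_{s,t}$ be the evolution from time $s$ to time $t$. We call $h(t,\cdot)=S_{s,t}f$ a solution, and we write $\bar h(t,x)=h(t,x)-h(t,0)$. Define
\[d(y,s;x,t)=(S_{s,t}|\cdot-y|)(x),\qquad D(s,t)=d(0,s;0,t).\]
In the homogeneous system we write $d^0$ for $d$. The map $S_{s,t}$ is monotone, commutes with adding constants, and fixes the functions $\pm x$. Hence $d$ is $1$-Lipschitz in $x$ and in $y$, it satisfies the triangle inequality, and
\begin{equation}\label{basic}
d(y,s;x,t)\ge|x-y|,\qquad h(t,x)\le h(s,y)+d(y,s;x,t)
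\end{equation}
for every solution. For an interval $I$ put $f_I=\min_{y\in I}(f(y)+|\cdot-y|)$. This function equals $f$ on $I$, and its configuration is full to the left of $I$ and empty to the right.

On the line, $D(0,t)$ is twice the current from the step, so $2J=\lim\E D(0,t)/t$ exists by subadditivity. The function $|\cdot|$ is the lowest state of a monotone heat bath dynamics. By the censoring inequality \cite{PW}, deleting updates makes the solution started from it stochastically smaller; for $q=0$ this holds pathwise. Comparison with the homogeneous system run at speeds $r$ and $1$ gives $r/4\le J\le1/4$. Thus $0<v<1$.

The limit shape of $d^0$ is the subadditive function
\[g(x,t)=\max_{|a|\le1}\Big(ax+\frac{1-a^2}2t\Big).\]
It equals $t/2+x^2/(2t)$ for $|x|\le t$, and $|x|$ otherwise. We use the following known results.

\begin{theorem}\label{thm:input}
Fix $a_0<1$.

(a) \textup{(\cite[Section 3 and Appendix B]{ACG}; see also \cite{LS})} For $t\ge1$ and $|x|\le a_0t$,
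\[\PP\big(|d^0(0,0;x,t)-g(x,t)|\ge\lambda t^{1/3}\big)\le Ce^{-c\lambda}.\]

(b) \textup{(\cite{TW})} The variable $2^{1/3}(1-x^2/t^2)^{-2/3}t^{-1/3}(g(x,t)-d^0(0,0;x,t))$ converges to the GUE Tracy--Widom law, uniformly in $|x|\le a_0t$.

(c) \textup{(\cite{ACH})} With $x=2J^{1/3}t^{2/3}y$ and $x'=vt+2J^{1/3}t^{2/3}y'$,
\[\frac{2Jt+v(x'-x)-d^0(x,0;x',t)}{2J^{2/3}t^{1/3}}\to\cS(y,y')\]
in law, uniformly on compact sets. The Airy sheet $\cS(y,y')$ has the same law as $\cS(-y,-y')$.
\end{theorem}

We work at a large scale $n$, with $n=L$ on the ring. Put
\[\ell=\log^5n,\qquad w=\log^7n,\qquad\kappa=2(p+q).\]
Let $K$ be a constant, as large as needed. Positions are taken in $[-n^2,n^2]$. Times are taken in a deterministic set made of the integers in $[-Kn,Kn]$ and at most $K$ other points of this interval. An event holds with overwhelming probability (w.o.p.) if its complement has probability $O(n^{-k})$ for every $k$, uniformly in this set and in the initial data. So we may take polynomially many union bounds, and the initial data may be random if they are independent of the later clocks.

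W.o.p.\ the clocks of each bond ring at most $R=\kappa(t-s)+\log^2n$ times in $(s,t]$. Also w.o.p., for all $f$ at once, $S_{s,t}f(x)$ is determined by $f$ and the clocks on $[x-R,x+R]$. Indeed, going backward in time, each end of the interval of dependence advances at rate at most $p+q$. We call this the \emph{light cone} bound.

For TASEP the second inequality in \eqref{basic} is an equality for some $y$; this is the envelope property used in \cite{Se}. The following substitute is proved in the Appendix.

\begin{lemma}\label{lem:var}
In any of the three systems, let $h$ be a solution started at time $s$. W.o.p., for every $(x,t)$ with $t\ge s$, there is $y$ with
\[|y-x|\le\kappa(t-s)+\log^3n,\qquad h(s,y)+d(y,s;x,t)\le h(t,x)+\log^3n .\]
If a second class particle is added at time $s$, one can take $y\le Q_s$ when $x\le Q_t$, and one can take $y\ge Q_s$ when $x\ge Q_t$.
\end{lemma}

A \emph{backward path} of $h$ from $(x,t)$ to time $s$ is a sequence of positions $\gamma_u$, $s\le u\le t$, with $\gamma_t=x$, such that for all times $t_0<\dots<t_k$ in $[s,t]$,
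\begin{equation}\label{path}
\sum_{i=1}^kd(\gamma_{t_{i-1}},t_{i-1};\gamma_{t_i},t_i)\le h(t_k,\gamma_{t_k})-h(t_0,\gamma_{t_0})+k\ell .
\end{equation}

\begin{lemma}\label{lem:path}
W.o.p., for $|x|\le Kn$ and any $y$ as in Lemma \ref{lem:var}, there is a backward path with $\gamma_s=y$ that stays within $O(n)$ of $x$.
\end{lemma}
\begin{proof}
Let $u$ be a median of the allowed times in $[s,t]$. Apply Lemma \ref{lem:var} from time $u$ to the solution $d(y,s;\cdot,\cdot)$. This gives a point $\gamma_u$ such that splitting $d(y,s;x,t)$ there increases it by at most $\log^3n$. Repeat on both halves. The depth is $O(\log n)$ and the durations decrease geometrically, so all points are within $O(n)$ of $x$.

At most $C(k+1)\log n$ of these splittings produce a subdivision that contains $t_0,\dots,t_k$. By the triangle inequality, the sum of $d$ along $\gamma$ through the times $s,t_0,\dots,t_k,t$ is at most $h(t,x)-h(s,y)+C(k+1)\log^4n$. Bound its first and last terms from below by \eqref{basic}.
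\end{proof}

All backward paths below come from this lemma. Call a pair $(y,s;x,t)$ \emph{free} if $\dist(x,\mathcal B)>\kappa(t-s)+\log^2n$. For a free pair, $d$ agrees w.o.p.\ with a copy of $d^0$. Put $\psi(u,\tau)=u^2/(\tau+|u|)$. This function is convex and homogeneous of degree one, so it is subadditive.

\begin{lemma}\label{lem:free}
Fix $a_0<1$ and $c_0>0$. W.o.p.\ every free pair, with $\Delta=x-y$ and $\tau=t-s$, satisfies
\begin{align}
d&\le g(\Delta,\tau)+(1+\tau)^{1/3}\log^2n&&\text{if }|\Delta|\le a_0\tau,\label{up}\\
d&\ge a\Delta+\tfrac{1-a^2}2\tau+c\psi(\Delta-a\tau,\tau)-(1+\tau)^{1/3}\log^2n&&\text{for all }|a|\le a_0.\label{low}
\end{align}
Moreover, if $c_0\tau\le|y|\le a_0\tau$, and on the ring also $|y|\le(1-c_0)L$, then
\begin{equation}\label{straight}
d(0,s;y,s+\tau),\ d(y,s;0,s+\tau)\le g(y,\tau)+w^2(1+\tau)^{1/3}.
\end{equation}
\end{lemma}
\begin{proof}
If $|\Delta|\le\frac{3+a_0}4\tau$, use Theorem \ref{thm:input}(a) and the identity $g(\Delta,\tau)-a\Delta-\frac{1-a^2}2\tau=(\Delta-a\tau)^2/(2\tau)$. For $\tau<1$ it suffices to count rings. If $|\Delta|$ is larger, then $d\ge|\Delta|$ gives
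\[d-a\Delta-\tfrac{1-a^2}2\tau\ge(1-a_0)\big(|\Delta|-\tfrac{1+a_0}2\tau\big)\ge c(|\Delta|+\tau).\]
For \eqref{straight}, cut the straight segment into pieces. The piece at the slow bond has duration $O(w)$ and costs $O(w)$. The other $O(\log n)$ pieces are free, with durations in geometric progression. Add \eqref{up} over them, with a slightly larger $a_0$.
\end{proof}

The points within distance $w$ of a slow bond form its \emph{strip}. Fix $\vartheta\in(0,v)$, with $\vartheta>|1-2\rho|$ on the ring, and put $c_1=(v^2-\vartheta^2)/4$. The next inequality says that the height grows faster along a path outside the strips than it does at the slow bond.

\begin{proposition}\label{prop:exc}
Fix $\delta>0$. W.o.p.\ the following holds for every backward path that is outside the strips at all times in $(t_1,t_2)$. With $\Delta=\gamma_{t_2}-\gamma_{t_1}$ and $\tau=t_2-t_1$,
\begin{align}
h(t_2,\gamma_{t_2})-h(t_1,\gamma_{t_1})&\ge g(\Delta,\tau)-\delta\tau-w/2,\label{exc}\\
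\bar h(t_2,\gamma_{t_2})-\bar h(t_1,\gamma_{t_1})&\ge\vartheta|\Delta|+c_1\tau-w.\label{master}
\end{align}
\end{proposition}
\begin{proof}
Cut $[t_1,t_2]$ into at most $1+2\tau/\log^6n$ pieces of duration at most $\log^6n$. All but the last are free. For a free piece, \eqref{low} and \eqref{basic} show that $d$ is at least $g$, minus $1-a_0$ times the duration, minus $2\log^4n$. For the last piece $d\ge g-\log^6n$. Take $1-a_0<\delta/2$, add, and use \eqref{path}. This gives \eqref{exc}.

Choose $M$ with $\E D(0,M)<(2J+c_1/4)M$ on the line. By the light cone bound the same holds on large rings. By subadditivity, $D(s,t)$ is at most a sum of independent copies of $D(0,M)$ and one shorter term. Each term is dominated by twice a Poisson variable. Chernoff's bound gives, w.o.p.,
\[h(t,0)-h(s,0)\le D(s,t)\le(2J+c_1/2)(t-s)+\log^2n.\]
Subtract this from \eqref{exc} with $\delta=c_1/2$, and use $g(\Delta,\tau)\ge\vartheta|\Delta|+(2J+2c_1)\tau$.
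\end{proof}

\section{Pinning and the second class particle}
\subsection{The line}
Put $w_1=\lceil6w/\vartheta\rceil$. In this subsection $h$ is a solution on the line started at time $0$, and $Q$ is a second class particle added to it.

\begin{lemma}\label{lem:line}
W.o.p.\ the following hold for $0\le t\le n$ and $|x|\le Kn$.

(a) If $\bar h(0,y)\ge-A$ for $|y|\le n^2$, then $\bar h(t,x)\ge\min(\vartheta|x|,c_1t-A)-3w$. For the step initial condition, $\bar h(t,x)\ge\vartheta|x|-3w$.

(b) If $|x|\le c_1t$, every backward path from $(x,t)$ to time $0$ has $\bar h(0,\gamma_0)\le2w$.

(c) Suppose $\bar h(0,y)>2w$ for $w_1\le|y|\le2\kappa n$. If $Q_0\ge w_1$ then $Q_t>c_1t$, and if $Q_0\le-w_1$ then $Q_t<-c_1t$.
\end{lemma}
\begin{proof}
(a) Take a backward path from $(x,t)$ to time $0$. If it visits the strip, apply \eqref{master} from the last visit to get $\bar h(t,x)\ge\vartheta|x|-3w$. Otherwise apply \eqref{master} on $[0,t]$, which gives $\bar h(t,x)\ge\bar h(0,\gamma_0)+\vartheta|x-\gamma_0|+c_1t-w$. Both claims follow.

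(b) Apply \eqref{master} from time $0$ to the first visit to the strip, or to time $t$ if there is no visit.

(c) Suppose $Q_0\ge w_1$ and $Q_t\le x=\lfloor c_1t\rfloor$. Then there is a backward path from $(x,t)$ with $w_1\le\gamma_0\le2\kappa n$, contrary to (b). The other case is symmetric.
\end{proof}

Part (c) says nothing when $|Q_0|<w_1$. We first push the particle out at a small probability. We then use this at a logarithmic scale, where we can afford enough attempts.

\begin{lemma}\label{lem:push}
If $n$ is large and $\bar h(0,y)\ge-\sqrt n$ for $|y|\le n^2$, then
\[\PP(|Q_{2n}|>c_1n/2)\ge\exp(-\log^{16}n).\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:line}(a), w.o.p.\ $\bar h(n,y)>2w$ for $w_1\le|y|\le2\kappa n$. In particular, first class particles occupy less than half of the block $[1,2w_1]$ and more than half of the block $(-2w_1,0]$. A sequence of at most $8w_1^2$ up-rings inside these blocks puts each block in the order: holes, $Q$ if it is present, first class particles. Afterwards $|Q|\ge w_1$. No height has decreased, and the height at $0$ is unchanged.

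With probability at least $\exp(-C\log^{15}n)$, exactly this sequence rings during $(n,n+n^{-2}]$, and no other clock in $[-3\kappa n,3\kappa n]$ rings. Now apply Lemma \ref{lem:line}(c) from time $n+n^{-2}$.
\end{proof}

\begin{proposition}\label{prop:escape}
If $\bar h(0,\cdot)\ge-c_1n/8$, then w.o.p.\ $|Q_n|>c_1n/2$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:line}(a), w.o.p.\ for all $t\in[n/4,n/2]$,
\begin{equation}\label{cone0}
\bar h(t,x)\ge\min(\vartheta|x|,c_1n/8)-3w,\qquad|x|\le2\kappa n.
\end{equation}
Let $n'=\lceil w^3\rceil$, and let $t_i$ be the multiples of $2n'$ in $[n/4,n/2]$. Given the past up to $t_i$, and given \eqref{cone0} at $t_i$, Lemma \ref{lem:push} applies at scale $n'$. It gives $|Q_{t_{i+1}}|\ge w_1$ with probability at least $\exp(-\log^{16}n')\ge n^{-1/2}$. There are more than $n/(10n')$ attempts, so w.o.p.\ $|Q_{t_i}|\ge w_1$ for some $i$. Apply Lemma \ref{lem:line}(c) from that time.
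\end{proof}

\subsection{The ring}
Now let $h$ be the height function of the first class particles on the stationary ring, with $h(0,0)=0$. Then
\[h(t,x+L)=h(t,x)+m,\qquad h(t,0)=2Jt+W(t),\qquad\vartheta L-|m|\ge cL.\]
If the last strip visited by a backward path is the one around $kL$, we call $k$ the \emph{root} of the path. Put $C_1=5/c_1$.

\begin{proposition}\label{prop:ring}
The following hold w.o.p.

(a) No backward path stays outside the strips for a time longer than $C_1L$. If a path has root $k$ and its last visit is at time $t_1$, then
\[|\gamma_t-kL|\le w_1\quad(t\le t_1),\qquad\dist(\gamma_t,L\Z)\ge\max\big(w,c_1(t-t_1)/5\big)\quad(t>t_1).\]

(b) $0\le D(s,t)-\big(h(t,0)-h(s,0)\big)\le Cw$ for $s<t$.

(c) $\dist(Q_t,L\Z)\ge cL$.
\end{proposition}
\begin{proof}
(a) Since $|\bar h(t,x)-mx/L|\le2L$, inequality \eqref{master} gives $c_1\tau\le4L+w$. This is the first claim. After enlarging $K$, every point therefore has a backward path with a root. Applying \eqref{master} from the last visit gives
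\begin{equation}\label{cone}
\bar h(t,x)\ge\min_{i\in\Z}\{im+\vartheta|x-iL|\}-3w.
\end{equation}
Let $t<t_1$ and $y=\gamma_t$, and let the next visit after $t$ be to the strip around $k'L$. By \eqref{master} and \eqref{cone}, for some $i$,
\[\vartheta\big(|y-iL|+|y-k'L|\big)\le(k'-i)m+6w.\]
This forces $i=k'$ and $|y-k'L|\le w_1$. In particular consecutive visits are to the same strip, so $k'=k$.

For $t>t_1$ we may assume $k=0$. By \eqref{master}, $\bar h(t,\gamma_t)\ge\vartheta|\gamma_t|+c_1(t-t_1)-3w$. Let $iL$ be the nearest slow bond, at distance $z>w$. Then $\bar h(t,\gamma_t)\le im+z\le\vartheta|\gamma_t|+2z$. Hence $c_1(t-t_1)\le5z$.

(b) A backward path from $(0,t)$ to time $s$ has $|\gamma_s|\le w_1$, by (a). Use \eqref{basic}, \eqref{path} and the Lipschitz property.

(c) By \eqref{cone}, $\bar h(s,\cdot)\ge-3w$ on an interval $I=[-c_2L,c_2L]$, with $0<c_2<1/2$. Let $t-s=\lfloor c_2L/(3\kappa)\rfloor$. By the light cone bound, the configurations at time $t$ within distance $t-s$ of $0$ are those of the line started from $h(s,\cdot)_I$, with the second class particle added if it lies in $I$. Apply Proposition \ref{prop:escape} at scale $t-s$.
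\end{proof}

\section{The current through the slow bond}
Write $\bar D(s,t)=D(s,t)-2J(t-s)$, and write $\|\cdot\|_k$ for the $L^k$ norm, $k\ge2$.

\begin{proposition}\label{prop:clt}
On the line, for $t\ge1$,
\[0\le\E\bar D(0,t)\le C\log^7(2+t),\qquad\|\bar D(0,t)\|_k\le C_k\sqrt t.\]
There is $\sigma>0$ such that $t^{-1/2}\bar D(0,t)$ converges to the normal law $N(0,4\sigma^2)$.
\end{proposition}
\begin{proof}
For $s<t<u$, consider the defect $D(s,t)+D(t,u)-D(s,u)\ge0$. Compare the line with a half filled ring of size about $4\kappa(u-s)$. By the light cone bound and Proposition \ref{prop:ring}(b), the defect is $O(\log^7(2+u-s))$ w.o.p. It is also dominated by twice a Poisson variable of mean $O(u-s)$, so the same bound holds in every $L^k$.

Let $t=2^jb$ with $b\ge1$. Repeated bisection gives
\begin{equation}\label{dyadic}
\bar D(0,t)=\sum_{i=1}^{2^j}\bar D((i-1)b,ib)-\sum_{l=1}^j\sum_{i=1}^{2^{j-l}}\xi_{l,i}.
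\end{equation}
For fixed $l$, the $\xi_{l,i}$ are the independent defects of intervals of length $2^lb$. Take expectations, divide by $2^j$ and let $j\to\infty$. We get $\E\bar D(0,b)=\sum_l2^{-l}\E\xi_{l,1}$, which proves the first claim.

By the Marcinkiewicz--Zygmund inequality, the centered double sum in \eqref{dyadic} has $L^k$ norm at most $C_k\sqrt{t/b}\,\log^7(2+b)$. Taking $b\in[1,2)$ proves the second claim. The same bound shows that $V(b)=\lim_j2^{-j}\Var D(0,2^jb)$ exists and that
\begin{equation}\label{varrate}
\big|\sqrt{\Var D(0,b)}-\sqrt{V(b)}\big|\le C\log^7(2+b).
\end{equation}
By the bound on the defect, $V$ is additive. It is nonnegative, so $V(b)=4\sigma^2b$ for some $\sigma\ge0$. The normal limit follows from \eqref{dyadic} with $b$ of order $\sqrt t$, and Lyapunov's theorem.

It remains to prove $\sigma>0$. There are arbitrarily large real $n$ at which $\frac d{dt}\E D(0,t)\ge J$. Let $h_s=S_{0,s}|\cdot|$ and $u_t(f)=\E S_{0,t}f(0)$. Let $I^\pm(x,s)$ be the expected change in $u_{n-s}(h_s)$ when one up-ring, respectively one down-ring, is applied to $h_s$ at bond $x$. Then $I^-\le0\le I^+\le2$. The generator commutes with the semigroup, so for each $s\in[0,n]$,
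\begin{equation}\label{kolm}
\sum_xr_x\big(pI^+(x,s)+qI^-(x,s)\big)=\frac d{dt}\E D(0,t)\Big|_{t=n}\ge J.
\end{equation}

We claim that $\sum_{|x|>w_1}I^+(x,s)\to0$ uniformly in $s$. For $|x|>2\kappa n$ the light cone estimate gives $I^+\le Ce^{-c|x|}$. Let $w_1<|x|\le2\kappa n$, and suppose the ring moves a particle from $x$ to $x+1$. Remove this particle. The configurations before and after the ring are recovered by adding a second class particle at $x$ or at $x+1$. The removal changes $\bar h$ by at most $2$. By Lemma \ref{lem:line}(a) and (c), w.o.p.\ both second class particles are on their original side of the slow bond at time $n$. The height at $0$ is then unaffected by the ring, and the claim follows.

The quadratic variation of the martingale $u_{n-s}(h_s)$, the Cauchy--Schwarz inequality and \eqref{kolm} now give
\[\Var D(0,n)\ge\int_0^n\sum_{|x|\le w_1}pr_xI^+(x,s)^2\,ds\ge\frac{cn}w.\]
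By \eqref{varrate}, this is impossible if $\sigma=0$.
\end{proof}

\begin{lemma}\label{lem:W}
On the stationary ring the following hold.

(a) $\big\|\sup_{s\le u\le t}|W(u)-W(s)|\big\|_k\le C_k(\sqrt{t-s}+w^2)$ for $0\le t-s\le KL$.

(b) For each $\epsilon>0$, w.o.p.\ $|W(t)-W(s)|\le L^\epsilon(1+|t-s|)^{1/2}$ for all real $s,t\in[-KL,KL]$.

(c) If $\sqrt L\le\tau\le KL$, then $\tau^{-1/2}W(\tau\,\cdot)\to2\sigma B$ in law, uniformly on compact sets.
\end{lemma}
\begin{proof}
Suppose $t-s\le L/(4\kappa)$. By Proposition \ref{prop:ring}(b) and the light cone bound, $W(t)-W(s)$ equals $\bar D(s,t)$ of the line up to $O(w)$, w.o.p.\ and in every $L^k$. Longer intervals are cut into boundedly many such pieces. So $\|W(t)-W(s)\|_k\le C_k(\sqrt{t-s}+w)$. For (a), apply dyadic chaining with $k>2$ down to intervals of length $w^2$. On these the oscillation of $W$ is w.o.p.\ $O(w^2)$. Part (b) follows from (a) by a union bound. In (c), tightness follows from (a). The finite dimensional limits follow from Proposition \ref{prop:clt}, because the values of $\bar D$ on disjoint intervals are independent.
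\end{proof}

\section{Splitting of the height function and asymptotic independence}
We continue on the stationary ring. The characteristic of speed $v$ through $(x,t)$ leaves the origin at time $e(x,t)=t-x/v$. Define
\begin{gather*}
\hat h(t,x)=h(t,x)-2Jt-vx,\qquad G(t,x)=\hat h(t,x)-W(e(x,t)),\\
\hat d(y,s;x,t)=d(y,s;x,t)-2J(t-s)-v(x-y).
\end{gather*}
The first lemma says that $W$ is transported along these characteristics. Put $\epsilon=10^{-3}$.

\begin{lemma}\label{lem:transport}
Fix $c_0>0$. The following hold w.o.p.

(a) $G(t,x)\le L^\epsilon(1+x)^{1/3}$ for $0\le x\le(1-c_0)L$.

(b) Let $\gamma$ have root $0$, with last visit at time $t_1$. Write $e_t=e(\gamma_t,t)$ and $G_t=G(t,\gamma_t)$. Then $|G_{t_1}|\le Cw$, and for $t_1\le s<t$,
\[G_t-G_s\ge c\psi(e_t-e_s,t-s)-L^\epsilon(1+t-s)^{1/3}.\]
\end{lemma}
\begin{proof}
For (a), apply \eqref{basic} and \eqref{straight} from the origin at time $\lfloor e(x,t)\rfloor$. The bound on $G_{t_1}$ follows from $|\gamma_{t_1}|\le w$.

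By Proposition \ref{prop:ring}(a), the path on $[s,t]$ can be cut into $O(\log L)$ free pieces. Put $u=e_t-e_s$ and $\tau=t-s$. Adding \eqref{low} with $a=v$ over the pieces gives
\[\hat h(t,\gamma_t)-\hat h(s,\gamma_s)\ge c\psi(u,\tau)-w(1+\tau)^{1/3}.\]
By Lemma \ref{lem:W}(b) and Young's inequality,
\[|W(e_t)-W(e_s)|\le L^{\epsilon/3}(1+|u|)^{1/2}\le\tfrac c2\psi(u,\tau)+CL^{2\epsilon/3}(1+\tau)^{1/3}.\qedhere\]
\end{proof}

Next we cut a short piece off both ends of the characteristic, as in slow decorrelation \cite{CFP}. Let $d_-$ belong to a homogeneous system that uses the clocks of the ring on the bonds in $[L^{3/4},x_L)$ and fresh clocks elsewhere. Define $\hat d_-$ from it as above. For $|t|\le L^{0.67}$ put
\begin{gather*}
s_0=-T_-+L^{0.8},\qquad s_1=-L^{0.8},\qquad z_t=\lfloor x_L-v(t-s_1)\rfloor,\\
Z=\{z:|e(z,s_0)+T_-|\le L^{0.69}\},\qquad
U(z')=\min_{z\in Z}\big\{W(e(z,s_0))+\hat d_-(z,s_0;z',s_1)\big\},\\
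\overline U_-(t)=U(z_t),\qquad\underline U_-(t)=\min_{|z'-z_t|\le L^{0.6}}U(z').
\end{gather*}
The reflected function $h(t,L-x)-m$ describes a stationary ring with $L-N$ particles and the same $W$. The same definitions for it give $d_+$, $\overline U_+$ and $\underline U_+$. The system $d_+$ uses the bonds in $(x_L,L-L^{3/4}]$. Hence $d_-$, $d_+$ and the clocks at distance less than $L^{3/4}$ from the slow bond are independent.

\begin{lemma}\label{lem:split}
W.o.p.\ the following hold for $|t|\le L^{0.67}$ and $|x-x_L|\le L^{0.55}$.

(a) $\hat h(t,x)\le\overline U_-(t)+L^{0.31}$.

(b) If a backward path from $(x,t)$ has root $k\le0$, then $\hat h(t,x)\ge\underline U_-(t)-L^{0.31}$.
\end{lemma}
\begin{proof}
Consider the tube $\{(y,s):s_0\le s\le s_1,\ |e(y,s)+T_-|\le L^{0.7}\}$. It stays at distance at least $vL^{0.8}/2$ from the ends of $[L^{3/4},x_L)$. By the light cone bound, $d=d_-$ for points of the tube whose times differ by at most $L^{3/4}$. Cut a backward path lying in the tube into $O(L^{1/4})$ such pieces. Use \eqref{path} in its own system and the triangle inequality in the other. This gives:
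\begin{equation}\label{tube}
\parbox{0.8\textwidth}{the height increment along such a path, in either system, is at least the value of $d$ between its ends in the other system, minus $L^{0.26}$.}
\end{equation}

(a) Let $z\in Z$ attain $U(z_t)$. In the system $d_-$, take a backward path of the solution $d_-(z,s_0;\cdot,\cdot)$ from $(z_t,s_1)$, with $\gamma_{s_0}=z$. All pairs are free in this system. By \eqref{up}, $\hat d_-(z,s_0;z_t,s_1)\le CL^{0.38}$. By \eqref{path} and \eqref{low},
\[\psi\big(e(\gamma_s,s)-e(z,s_0),s-s_0\big)\le CL^{0.38}\]
for every $s$, so the path lies in the tube. By \eqref{tube}, $\hat d\le\hat d_-+L^{0.26}$ between its ends. Now use
\[\hat h(t,x)\le\hat h(s_0,z)+\hat d(z,s_0;z_t,s_1)+\hat d(z_t,s_1;x,t).\]
The first term is at most $W(e(z,s_0))+L^{0.27}$, by Lemma \ref{lem:transport}(a). The last pair is free, and by \eqref{up} it contributes at most $CL^{1.1-0.8}$.

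(b) Suppose $k<0$. The path $\gamma-kL$ has root $0$, so $G(t,x-kL)\ge-L^{0.34}$ by Lemma \ref{lem:transport}(b). But
\[G(t,x-kL)=G(t,x)-|k|(vL-m)+O(L^{0.51}),\]
which contradicts Lemma \ref{lem:transport}(a). Hence $k=0$.

For $t_1\le s<t$, Lemma \ref{lem:transport} gives $G_s\ge-L^{0.335}$ and $G_t\le L^{0.335}$. Therefore $\psi(e_t-e_s,t-s)\le CL^{0.335}$, and so $|e_s+T_-|\le3L^{0.67}$. At $s=t_1$ this shows $t_1=-T_-+O(L^{0.67})<s_0$. It also shows that $\gamma_{s_0}\in Z$ and that $\gamma$ lies in the tube on $[s_0,s_1]$. At $s=s_1$ the bound on $\psi$ gives $|e_t-e_{s_1}|\le L^{0.58}$, so $|\gamma_{s_1}-z_t|\le L^{0.6}$. Finally, Lemma \ref{lem:transport}(b), \eqref{tube} and \eqref{low} give, in this order,
\begin{align*}
\hat h(s_0,\gamma_{s_0})&\ge W(e_{s_0})-L^{0.27},\\
\hat h(s_1,\gamma_{s_1})-\hat h(s_0,\gamma_{s_0})&\ge\hat d_-(\gamma_{s_0},s_0;\gamma_{s_1},s_1)-L^{0.26},\\
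\hat h(t,x)-\hat h(s_1,\gamma_{s_1})&\ge-L^{0.27}.
\end{align*}
Add the three inequalities.
\end{proof}

\begin{proposition}\label{prop:Q}
W.o.p., for $|t|\le L^{0.67}$,
\[\underline U_+(t)-\overline U_-(t)-2L^{0.31}\le2v(Q_t-x_L)\le\overline U_+(t)-\underline U_-(t)+2L^{0.31}.\]
\end{proposition}
\begin{proof}
Let $s=-\lceil2C_1L\rceil$, and lift $Q$ so that $1\le Q_s\le L$. By Proposition \ref{prop:ring}(c), $w_1<Q_s<L-w_1$. Let $|x-x_L|\le L^{0.55}$. If $x\le Q_t$, there is a backward path from $(x,t)$ with $\gamma_s\le Q_s$. By Proposition \ref{prop:ring}(a), its root is at most $0$. Lemma \ref{lem:split}(b) and the reflection of Lemma \ref{lem:split}(a) give
\[vx+\underline U_--L^{0.31}\le h(t,x)-2Jt\le m+v(L-x)+\overline U_++L^{0.31}.\]
That is, $2v(x-x_L)\le\overline U_+-\underline U_-+2L^{0.31}$. Symmetrically, $x\ge Q_t$ implies $2v(x-x_L)\ge\underline U_+-\overline U_--2L^{0.31}$.

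The four variables $\overline U_\pm,\underline U_\pm$ are w.o.p.\ $O(L^{0.51})$, by Lemmas \ref{lem:free} and \ref{lem:W}. Taking the two extreme values of $x$ therefore shows that $|Q_t-x_L|\le L^{0.55}$. Now take $x=Q_t$.
\end{proof}

\section{Convergence results}
\subsection{Uniform bounds}
\begin{lemma}\label{lem:mom}
Let $|t|\le L^{0.67}$, and let $U_*$ be $\overline U_-(t)$ or $\underline U_-(t)$. Then
\[\|U_*-W(t-T_-)\|_k\le C_kL^{1/3}.\]
The probability that a minimizing $z$ has $|e(z,s_0)-(t-T_-)|>ML^{2/3}$ tends to $0$ as $M\to\infty$, uniformly in large $L$. The same holds on the other side.
\end{lemma}
\begin{proof}
For the upper bound take $z'=z_t$ and $e(z,s_0)=t-T_-+O(1)$, and use Theorem \ref{thm:input}(a).

For the lower bound, divide $Z$ into blocks on which $e(z,s_0)-(t-T_-)\in[i,i+1)L^{2/3}$. On block $i$, for $|z'-z_t|\le L^{0.6}$,
\[g(z'-z,s_1-s_0)-2J(s_1-s_0)-v(z'-z)\ge(ci^2-C)L^{1/3}.\]
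By Lemma \ref{lem:W}(a) and Lemma \ref{lem:interval}, the minimum over this block is at least $W(t-T_-)+(ci^2-Y_i)L^{1/3}$, where $\|Y_i\|_k\le C_k(1+|i|)^{1/2}$ for all $k$. By Markov's inequality and a union bound, all moments of $\sup_i(Y_i-ci^2/2)_+$ are bounded. Both claims follow.
\end{proof}

\subsection{Identifying the limit}
By Proposition \ref{prop:Q}, Lemma \ref{lem:mom} and stationarity, for every $t$,
\begin{equation}\label{Qmom}
\big\|2v(Q_t-x_L)-W(t-T_+)+W(t-T_-)\big\|_k\le C_kL^{1/3}.
\end{equation}
Note that $T_\pm=T\mp m/(2v^2)$. By \eqref{Qmom} and Lemma \ref{lem:W}(a), the rescaled variables in Theorems \ref{thm:ring} and \ref{thm:hidden} have bounded moments of every order. So it suffices to prove convergence in law.

\begin{proof}[Proof of Theorem \ref{thm:ring}]
Part (b) follows from \eqref{Qmom} and Lemma \ref{lem:W}(c), with $\tau=|m|/v^2$.

For (a), let $a_L=2v\alpha_L=2J^{2/3}T^{1/3}$. Parametrize $z$ and $z'$ by
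\[e(z,s_0)=-T+\beta_Ly,\qquad e(z',s_1)=-T+\beta_Ly'.\]
Since $(s_1-s_0)/T\to1$, Theorem \ref{thm:input}(c) gives $-\hat d_-/a_L\to\cS_-(y,y')$. The same holds on the other side. Since $4\sigma^2\beta_L/a_L^2=2\varsigma^2$, Lemma \ref{lem:W}(c) gives
\[\frac{W(-T)-W(-T+\beta_Ly)}{a_L}\to\sqrt2\,\varsigma B(y).\]
By Proposition \ref{prop:ring}(b), these increments of $W$ are w.o.p.\ determined up to $O(w)$ by the clocks within $O(L^{2/3})$ of the slow bond. Hence the three limits hold jointly, and $B,\cS_-,\cS_+$ are independent.

Let $t=\beta_Lu$. Every $z'$ with $|z'-z_t|\le L^{0.6}$ has $y'=u-b+o(1)$. On the other side $y'=u+b+o(1)$. By Lemma \ref{lem:mom} we may restrict $y$ to a large compact set. Therefore
\[\frac{W(-T)-\overline U_\pm(t)}{a_L}\quad\text{and}\quad\frac{W(-T)-\underline U_\pm(t)}{a_L}\]
both converge to $\fh_\pm(u\pm b)$, jointly for finitely many $u$. In Proposition \ref{prop:Q} the term $W(-T)$ cancels, and (a) follows.
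\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hidden}]
Repeat the last argument at $t=0$, with $T$ replaced by $T_-$ on the left and by $T_+$ on the right. The windows around $-T_-$ and $-T_+$ are now disjoint, so the two Brownian motions are independent. Finally $T_-/T\to2\lambda$ and $T_+/T\to2-2\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:var}]
We have $\fh_-(-b)\ge\cS_-(0,-b)$. The latter is a shifted Tracy--Widom variable independent of $\fh_+$. Hence $\PP(\fh_-(-b)-\fh_+(b)>s)\ge ce^{-Cs^{3/2}}$ for $s\geq0$. So the limit in Theorem \ref{thm:ring}(a) is neither constant nor Gaussian. Every sequence of rings has a subsequence to which (a) or (b) applies, which gives the order of the variance.
\end{proof}

\section{Invariant measures}
We now work on the line. We use two results of Liggett \cite{L76}, \cite[Section VIII.3]{L85} on homogeneous ASEP. Its translation invariant stationary measures are mixtures of the $\nu_\rho$. The translation invariant stationary measures of two coupled copies are carried by ordered pairs.

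Let $\mu$ be an extremal invariant measure, and let $h$ be the stationary solution for $t\in\R$, with $h(0,0)=0$. Put $f=h(0,\cdot)$. The mean current $j$ is the same at every bond. By the ergodic theorem, $h(t,0)=2jt+o(|t|)$ almost surely. By \eqref{basic}, $j\le J$.

\subsection{Zero current}
Let $a_x$ and $b_x$ be the probabilities of the patterns $10$ and $01$ at bond $x$. Then $a_x=j/r_x+q(b_x-a_x)$, and the partial sums of $b_x-a_x$ lie in $[-1,1]$. So $j\ge0$.

Let $j=0$. If $q=0$, all $a_x$ vanish, so the configuration is frozen and we are in case (1) of the theorem. If $q>0$, then $\sum a_x<\infty$, so $\mu$ lives on the countable set of configurations that are constant near each end. On each communicating class, the chain is reversible for the measure in which a right jump multiplies the weight by $p/q$. The class carries an invariant probability exactly when this measure is finite. The measure does not depend on $r$, so by \cite{L76} we get precisely the measures in case (1).

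\subsection{Densities at infinity}
From now on $j>0$. Put $\theta=\sqrt{1-4j}\in[v,1)$.

\begin{lemma}\label{lem:slope}
At each end of $\Z$, $f(x)/|x|$ converges almost surely to a deterministic limit, which is $\theta$ or $-\theta$.
\end{lemma}
\begin{proof}
By the Borel--Cantelli lemma, the estimates of Section 2 hold at all large integer scales. Put $\tilde h=h-2jt$. Apply \eqref{straight} in both time directions, with $\tau=\lceil|x|/\theta\rceil$. This gives
\begin{equation}\label{twoside}
|\tilde h(t,x)|\le\theta|x|+o(|x|+|t|).
\end{equation}
Fix a large integer $M$. Take a backward path from the point $n$ at time $0$ to the time $-\tau=-Mn$, and let $z=\gamma_{-\tau}$. Note that $g(\Delta,s)-2js\ge\theta|\Delta|$. So if the path visits the strip, or if $z\le0$, then \eqref{exc} and \eqref{twoside} give $f(n)\ge\theta n-o(n)$.

In the remaining case they give
\[g(z-n,\tau)-2j\tau-\theta(z-n)\le2\theta n+o(n),\]
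so $(z-n)/\tau=\theta+O(M^{-1/2})$. For $n\le y\le2n$, the segment from $(z,-\tau)$ to $(y,0)$ consists of $O(M)$ free pieces. By \eqref{up} and \eqref{exc},
\[f(y)-f(n)\le g(z-y,\tau)-g(z-n,\tau)+o(n)\le-\theta(y-n)+CM^{-1/2}n.\]

Put $\phi(n)=f(n)/n+\theta$, which lies in $[-o(1),2\theta+o(1)]$. We have shown that for each $\delta\in(0,\theta)$ and all large $n$,
\[\phi(n)<2\theta-\delta\quad\Longrightarrow\quad y\phi(y)\le n(\phi(n)+\delta)\ \text{ for }n\le y\le2n.\]
Suppose $\phi$ does not tend to $2\theta$. For small $\delta$, the hypothesis then holds for some large $n$, and by induction for every $2^kn$. It follows that $\limsup\phi\le2\delta$, so $\phi\to0$. The limit is unchanged by the dynamics, so it is deterministic by extremality. The other end is symmetric.
\end{proof}

Call an end \emph{outgoing} if the limit is $\theta$ and \emph{incoming} if it is $-\theta$. The names give the direction of the characteristics there.

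\subsection{The slow bond does not hold a shock}
Fluctuations were used to exclude stationary shocks of homogeneous exclusion processes in \cite{BLM}. Here we know nothing about the fluctuations of $f$. We condition on $f$ and use only those created by the dynamics.

\begin{proposition}\label{prop:noshock}
If one end is incoming, then $j<J$ and the other end is outgoing.
\end{proposition}
\begin{proof}
Let the left end be incoming. Put $\delta=\min(\theta,1-\theta)/2$. For $n\le t\le(1+\delta/2)n$ define
\[Y=\{y\in\Z:|y+\theta n|\le\delta n\},\qquad F_t=\min_{y\in Y}\{f(y)+g(y,t)\}.\]
The claims in Step 1 hold with probability tending to one, uniformly in $t$.

\emph{Step 1: the height at the slow bond comes from the left.} Let $k=\lceil w^2\rceil$. By stationarity, $\bar h(t,-k)<-3w$. Take a backward path from $(-k,t)$ to time $0$. By \eqref{master} it does not visit the strip, and
\[-|\gamma_s|\le\bar h(s,\gamma_s)\le-c_1(t-s)-2w.\]
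It also cannot jump over the strip. Indeed, if $\gamma_s>0>\gamma_{s'}$ at consecutive times $s<s'$, then \eqref{path} and \eqref{basic} give $h(s',\gamma_{s'})\ge h(s,0)$, and so $\bar h(s',\gamma_{s'})>-w$. Thus the path stays negative and can be cut into $O(\log n)$ free pieces.

Add \eqref{low} over these pieces. With $a=\theta$, and since $h(t,-k)=2jt+o(n)$, we get $\gamma_0=-\theta t+o(n)$. So $\gamma_0\in Y$. With $a=|\gamma_0|/t$ we get the lower bound in
\begin{equation}\label{hF}
|h(t,0)-F_t|\le n^{0.34}.
\end{equation}
The upper bound is \eqref{straight}.

Let $d^0$ share the clocks of the line on the negative bonds and use fresh clocks elsewhere. Let $\Gamma^-$ be the minimum of $f(y)+\sum d^0$ over all chains of free pairs, with negative positions, that lead from a point $(y,0)$ with $y\in Y$ to $(-k,t)$. We have $d=d^0$ on such pairs. By \eqref{basic} and \eqref{path},
\begin{equation}\label{hGamma}
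|h(t,0)-\Gamma^-|\le3w^2 .
\end{equation}

\emph{Step 2: $j<J$.} Suppose $j=J$. By Proposition \ref{prop:clt}, the nonnegative variable $D(0,t)-h(t,0)$ has mean $O(w)$. By \eqref{hF}, $(D(0,t)-F_t)/\sqrt t\to0$ in probability. This is impossible, because $F_t$ is independent of $D(0,t)$ and $\sigma>0$.

\emph{Step 3: given $f$, the height still fluctuates on the scale $n^{1/3}$.} We first choose $t$ so that the minimum in $F_t$ is nondegenerate. The function $\Phi(\lambda)=\min_{y\in Y}\{f(y)+\lambda y^2\}$ is concave on $\R$, and the measure $-\Phi''$ has mass at most $n^2$. By the Hardy--Littlewood maximal inequality, outside a set of $\lambda$ of length $C/(An)$ we have
\[\Phi(\lambda+u)\ge\Phi(\lambda)+uy_*^2-An^3u^2\qquad\text{for all }u\in\R,\]
where $y_*$ is the minimizer at $\lambda$. Insert $\Phi(\lambda+u)\le f(y)+(\lambda+u)y^2$ and optimize in $u$. For $\lambda=1/(2t)$ the result is
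\begin{equation}\label{generic}
f(y)+g(y,t)\ge F_t+c(y-y_*)^2/n,\qquad y\in Y.
\end{equation}
If $A$ is a large constant, this holds for at least half of the values of $t$. By Fubini's theorem we can fix a deterministic $t=t(n)$ for which \eqref{generic} has probability at least $1/2$.

Condition on such an $f$. By the triangle inequality, $\Gamma^-\ge\min_{y\in Y}\{f(y)+d^0(y,0;0,t)\}-k$. Apply Lemma \ref{lem:interval} to blocks of $Y$ of length $n^{2/3}$ and use \eqref{generic}. For a large constant $M$ we get
\begin{equation}\label{high}
\PP\big(\Gamma^-\ge F_t-Mn^{1/3}\mid f\big)\ge1/2.
\end{equation}
On the other hand, cut the segment from $(y_*,0)$ to $(0,t)$ as in the proof of \eqref{straight}. The first piece has duration of order $n$. By Theorem \ref{thm:input}(b), for each $M'$ it has $d-g\le-M'n^{1/3}$ with probability bounded below. The other pieces are independent of it. By Theorem \ref{thm:input}(a), the sum of $|d-g|$ over them has mean $O(n^{1/3})$. Hence
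\begin{equation}\label{lowprob}
\PP\big(h(t,0)\le F_t-(M+1)n^{1/3}\mid f\big)\ge c.
\end{equation}

\emph{Step 4: the right end is outgoing.} Suppose it is incoming. Then \eqref{hGamma} also holds for the mirror image $\Gamma^+$, which is independent of $\Gamma^-$ given $f$. Run a second copy from the same $f$ with independent clocks, and let $\Gamma'$ be its version of $\Gamma^-$. The pairs $(\Gamma^-,\Gamma^+)$ and $(\Gamma',\Gamma^+)$ have the same law. So $|h(t,0)-\Gamma'|\le9w^2$ with probability tending to one. But $h(t,0)$ and $\Gamma'$ are independent given $f$, so this contradicts \eqref{high} and \eqref{lowprob}.
\end{proof}

\subsection{Maximal current}
Let $f$ be any height function with $f\ge f(0)-c_1n/8$ on $[-3\kappa n,3\kappa n]$. Shrink this interval $I$ to $\{0\}$ one point at a time. The configurations of consecutive functions $f_I$ differ in at most one site, and each satisfies the hypothesis of Proposition \ref{prop:escape}. Together with the light cone bound, this shows that w.o.p.\ the processes started from $f$ and from the step agree on $[-c_1n/2,c_1n/2]$ at time $n$.

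By Lemma \ref{lem:line}(a), we may take for $f$ the step solution at any time $s\le n$. So its laws at times $n$ and $n+s$ on a fixed window differ by $O(1/n)$. Hence the step process converges to an invariant measure $\mu_*$, which has current $J$. Moreover, every invariant measure under which $\inf f>-\infty$ almost surely equals $\mu_*$. This includes every extremal measure with two outgoing ends.

No invariant measure has current larger than $J$, so almost every extremal component of $\mu_*$ has current $J$. By Proposition \ref{prop:noshock} it has two outgoing ends, and so it equals $\mu_*$. Thus $\mu_*$ is extremal and has the densities in case (3).

\subsection{Smaller currents}
There remains the case of exactly one incoming end. By reflection, assume it is the left one. Then $f(x)=\theta x+o(|x|)$ and $j<J$. So the density is $\rho=(1-\theta)/2\in(0,\rho_-)$ at both ends, and $j=\rho(1-\rho)$. The next proposition completes the proof of Theorem \ref{thm:inv}.

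\begin{proposition}
For each $\rho\in(0,\rho_-)$ there is exactly one extremal invariant measure with density $\rho$ at both ends.
\end{proposition}
\begin{proof}
\emph{Uniqueness.} Given two such measures, let $(\eta,\zeta)$ be a stationary basic coupling of them. We first follow Liggett's argument \cite{L76}. Consider a limit point of the Ces\`aro averages of the shifts of this coupling towards either end. Its marginals are mixtures of Bernoulli measures with mean density $\rho$ and mean current $\rho(1-\rho)$, so they equal $\nu_\rho$. It is carried by ordered pairs, hence by equal pairs.

Thus there are intervals increasing to $\Z$ into which discrepancies enter at a rate tending to $0$. By stationarity, the rate at which they annihilate is $0$. So discrepancies of opposite signs are never adjacent. But two consecutive discrepancies can be made adjacent by finitely many up-rings: sort the sites between them, then move the left one through the holes and the right one through the particles. Hence $\eta$ and $\zeta$ are almost surely ordered.

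Suppose that, with positive probability, $\eta_0\le\zeta_0$ and $\eta_0(x_0)<\zeta_0(x_0)$. Let $\Xi_n$ be the integrated current of $\zeta$ minus that of $\eta$, across bond $x_0$ up to time $n$. It is integer valued, its increments are stationary and integrable, and $\Xi_n/n\to0$. By the recurrence theorem \cite{At}, such a sequence almost surely vanishes infinitely often. We show that on our event $\Xi_n\ge1$ for all large $n$.

Add the discrepancies in $[-2\kappa n,2\kappa n]$ to $\eta_0$ one at a time. Each becomes a second class particle $Q$ for an intermediate configuration, and it contributes $\mathbf 1_{Q_n>x_0}-\mathbf 1_{Q_0>x_0}$ to $\Xi_n$. The other discrepancies are outside the light cone. So it suffices to show that $Q_0\ge x_0$ implies $Q_n>x_0$.

Condition on the initial pair. By the Borel--Cantelli lemma, our estimates hold for all the intermediate configurations once $n$ is large. Their solutions $h'$, normalized by $h'(0,0)=0$, satisfy $h'(0,y)=\theta y+o(n)$ uniformly for $|y|\le2\kappa n$. If $Q_n\le x_0\le Q_0$, there is a backward path from $(x_0,n)$ with $\gamma_0\ge x_0$. By Lemma \ref{lem:line}(b), $\gamma_0=o(n)$. Then
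\[h'(n,0)\ge D(0,n)-o(n)=2Jn-o(n).\]
But \eqref{straight}, used from the point $-\theta n$, gives $h'(n,0)\le2jn+o(n)$. This contradicts $j<J$. Hence $\eta=\zeta$ almost surely.

\emph{Existence.} Let $\zeta$ be homogeneous ASEP with law $\nu_\rho$. Let $\eta$ be the process on the line started from $\zeta_0\mathbf 1_{x\le0}$, with the clocks of $\zeta$ thinned at the slow bond. Let $\xi$ start from the same configuration, use the clocks of $\zeta$, and lose every particle that reaches site $1$. Then $\xi\le\eta$ and $\xi\le\zeta$. The number of particles lost by $\xi$ is at least the integrated current of $\zeta$ across bond $0$.

Take a limit point of the time averages of the joint law. In it, $\xi$ is stationary, is dominated by $\nu_\rho$, and has current at least $\rho(1-\rho)$. A Ces\`aro limit of its shifts towards $-\infty$ is a mixture of measures $\nu_{\rho'}$ with $\rho'\le\rho<1/2$, so it must be $\nu_\rho$. Hence $\zeta-\xi$ has mean density $0$ at $-\infty$, and $\eta$ has density at least $\rho$ there. Also, $\eta$ is dominated by the step process, so its density at $+\infty$ is at most $\rho_-$.

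By what we have proved, almost every extremal component of the law of $\eta$ is either $\mu_*$ or has a density $\rho'\in[\rho,\rho_-)$ at both ends. Its current is at least $\rho(1-\rho)$, with equality only if $\rho'=\rho$. On the other hand, \eqref{straight}, used from the point $-(1-2\rho)t$, shows that the mean current of $\eta$ is at most $\rho(1-\rho)$. So almost every component has density $\rho$ at both ends.
\end{proof}

\section{Appendix}
\begin{proof}[Proof of Lemma \ref{lem:var}]
First suppose that all clocks are independent. We follow labels on discrepancies, as Bal\'azs and Sepp\"al\"ainen do in \cite{BS}. Write $f=h(s,\cdot)$ and $S=S_{s,t}$, and let $\eta_I$ be the configuration of $f_I$.

Split a finite interval $I$ into a left part $I_1$ and a right part $I_2$. Then $\eta_{I_1}\le\eta_I\le\eta_{I_2}$. Mark the sites of $\eta_I-\eta_{I_1}$ by $2$ and those of $\eta_{I_2}-\eta_I$ by $3$. Reading the marks from left to right gives a finite word. An inversion is a pair with a $2$ to the left of a $3$. Initially there are none.

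Condition on the evolution of the pair $(\eta_{I_1},\eta_{I_2})$. Rings between two marked sites do not affect this pair, so they remain Poisson. They change $23$ to $32$ at rate $pr_x$, and $32$ to $23$ at rate $qr_x$. Each of these exchanges is reversible for the weight $(q/p)^{\#\text{inversions}}$. This weight dominates the initial law of the word, so it dominates the law at time $t$. The number of words with $k$ inversions is at most the number of partitions of $k$, which is at most $e^{C\sqrt k}$. Hence w.o.p.\ there are at most $\log^2n$ inversions.

Now $Sf_{I_1}(x)-Sf_I(x)$ is twice the number of $2$'s in $(-\infty,x]$, and $Sf_{I_2}(x)-Sf_I(x)$ is twice the number of $3$'s in $(x,\infty)$. The product of these two numbers is at most the number of inversions. Therefore
\[\min\big(Sf_{I_1}(x),Sf_{I_2}(x)\big)\le Sf_I(x)+2\log n.\]
Start from the light cone interval $I$ of $(x,t)$, for which $Sf_I(x)=h(t,x)$. Halve it $O(\log n)$ times, always keeping the better half. We end at a point $y\in I$ with
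\begin{equation}\label{approx}
f(y)+d(y,s;x,t)\le h(t,x)+O(\log^2n).
\end{equation}

Next add the second class particle to the configuration $\eta$ of $f$, and let $f^l=f_{(-\infty,Q_s]}$, with configuration $\eta^l$. Among the discrepancies between $\eta^l$ and $\eta+\delta_Q$, the particle $Q$ has the lowest priority and is initially the leftmost. Condition on this pair of processes. The number of discrepancies to the left of $Q$ is a birth and death chain whose moves are reversible for $(q/p)^k$. As above, w.o.p.\ it is at most $\log^2n$ at time $t$. So $x\le Q_t$ implies $Sf^l(x)\le h(t,x)+2\log^2n$.

Let $y'$ be given by \eqref{approx} for $f^l$, and put $y=\min(y',Q_s)$. By the Lipschitz property, $y$ satisfies \eqref{approx} for $f$. By the light cone bound, $Q_s\ge x-\kappa(t-s)-O(\log^2n)$, so $y$ is close enough to $x$. The case $x\ge Q_t$ is the same, with $f_{[Q_s,\infty)}$. There $Q$ has the highest priority and is initially the rightmost.

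On the ring, first let $t-s\le L/(4\kappa)$. The events $\{x\le Q_t\}$ and $\{x\ge Q_t\}$ are determined by the two coupled height functions at $x-1$ and $x$. So the whole statement concerns a light cone of width less than $L$, where the clocks are independent. For longer times, apply this on boundedly many consecutive intervals and use the triangle inequality. The inequality between the point and $Q$ passes from each interval to the previous one, and the total error is $O(\log^2n)$.
\end{proof}

The last lemma uses the device of extending a path at both ends, as in \cite{BSiS}.

\begin{lemma}\label{lem:interval}
Fix $a_0<1$. Let $I,I'$ be intervals of length $O(t^{2/3})$, with $|x'-x|\le a_0t$ on $I\times I'$. For large $t$,
\[\PP\Big(\min_{x\in I,\,x'\in I'}\big\{d^0(x,0;x',t)-g(x'-x,t)\big\}\le-\lambda t^{1/3}\Big)\le Ce^{-c\lambda}.\]
\end{lemma}
\begin{proof}
Fix $z\in I$ and $z'\in I'$, and let $(x,x')$ be a minimizing pair. By the triangle inequality,
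\begin{multline*}
d^0(x,0;x',t)\ge d^0(2z-z',-t;2z'-z,2t)\\-d^0(2z-z',-t;x,0)-d^0(x',t;2z'-z,2t).
\end{multline*}
If $d^0$ is replaced by $g$, the two sides agree up to $O(t^{1/3})$. The pair $(x,x')$ is independent of the clocks outside $(0,t]$. So Theorem \ref{thm:input}(a) applies to each of the three terms on the right.
\end{proof}

\begin{thebibliography}{BSaS}
\bibitem[ACG]{ACG} A. Aggarwal, I. Corwin and P. Ghosal. The ASEP speed process. \emph{Adv. Math.} 422, 2023. arXiv:2204.05395.
\bibitem[ACH]{ACH} A. Aggarwal, I. Corwin and M. Hegde. Scaling limit of the colored ASEP and stochastic six-vertex models. arXiv:2403.01341.
\bibitem[At]{At} G. Atkinson. Recurrence of co-cycles and random walks. \emph{J. London Math. Soc.} 13, 1976.
\bibitem[BS]{BS} M. Bal\'azs and T. Sepp\"al\"ainen. Fluctuation bounds for the asymmetric simple exclusion process. \emph{ALEA} 6, 2009.
\bibitem[BSaS]{BSaS} R. Basu, S. Sarkar and A. Sly. Invariant measures for TASEP with a slow bond. arXiv:1704.07799.
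\bibitem[BSiS]{BSiS} R. Basu, V. Sidoravicius and A. Sly. Last passage percolation with a defect line and the solution of the slow bond problem. arXiv:1408.3464.
\bibitem[BLM]{BLM} M. Bramson, T. M. Liggett and T. Mountford. Characterization of stationary measures for one-dimensional exclusion processes. \emph{Ann. Probab.} 30, 2002.
\bibitem[CFS]{CFS} S. Chhita, P. L. Ferrari and H. Spohn. Limit distributions for KPZ growth models with spatially homogeneous random initial conditions. \emph{Ann. Appl. Probab.} 28, 2018.
\bibitem[CFP]{CFP} I. Corwin, P. L. Ferrari and S. P\'ech\'e. Universality of slow decorrelation in KPZ growth. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 48, 2012.
\bibitem[DOV]{DOV} D. Dauvergne, J. Ortmann and B. Vir\'ag. The directed landscape. \emph{Acta Math.} 229, 2022.
\bibitem[FF]{FF} P. A. Ferrari and L. R. G. Fontes. Shock fluctuations in the asymmetric simple exclusion process. \emph{Probab. Theory Related Fields} 99, 1994.
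\bibitem[FGN]{FGN} P. L. Ferrari, P. Ghosal and P. Nejjar. Limit law of a second class particle in TASEP with non-random initial condition. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 55, 2019.
\bibitem[FN]{FN} P. L. Ferrari and P. Nejjar. The second class particle process at shocks. \emph{Stochastic Process. Appl.} 170, 2024.
\bibitem[JL]{JL} S. A. Janowsky and J. L. Lebowitz. Finite-size effects and shock fluctuations in the asymmetric simple-exclusion process. \emph{Phys. Rev. A} 45, 1992.
\bibitem[LS]{LS} B. Landon and P. Sosoe. Tail estimates for the stationary stochastic six vertex model and ASEP. arXiv:2308.16812.
\bibitem[L76]{L76} T. M. Liggett. Coupling the simple exclusion process. \emph{Ann. Probab.} 4, 1976.
\bibitem[L85]{L85} T. M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.
\bibitem[L99]{L99} T. M. Liggett. \emph{Stochastic Interacting Systems: Contact, Voter and Exclusion Processes}. Springer, 1999.
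\bibitem[MQR]{MQR} K. Matetski, J. Quastel and D. Remenik. The KPZ fixed point. \emph{Acta Math.} 227, 2021.
\bibitem[PW]{PW} Y. Peres and P. Winkler. Can extra updates delay mixing? \emph{Comm. Math. Phys.} 323, 2013.
\bibitem[Se]{Se} T. Sepp\"al\"ainen. Hydrodynamic profiles for the totally asymmetric exclusion process with a slow bond. \emph{J. Stat. Phys.} 102, 2001.
\bibitem[TW]{TW} C. A. Tracy and H. Widom. Asymptotics in ASEP with step initial condition. \emph{Comm. Math. Phys.} 290, 2009.
\bibitem[Z]{Z} X. Zhang. $t^{1/3}$ fluctuation around the shock of TASEP with random initial condition. arXiv preprint, 2024.
\end{thebibliography}

\end{document}
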